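\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,left=2.5cm,right=2.5cm,bottom=3.5cm,top=3cm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem*{theon}{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\an}{\mathrm{an}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\eps}{\epsilon}
\newcommand{\f}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{\textbf{A non-archimedean Calabi-Yau theorem beyond skeleta}}
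\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the non-archimedean Calabi-Yau problem on smooth projective varieties, in any residue characteristic, for measures which give little mass to thin tubes around hypersurfaces. This characterizes the measures with a H\"older continuous solution, gives the sharp exponent, and applies to $p$-adic volume forms. We also show that in dimension at least two no size condition characterizes the measures with a continuous solution.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

By Yau's solution of the Calabi conjecture \cite{Ya}, a positive metric on an ample line bundle over a compact complex manifold can be prescribed through its volume form. Ko{\l}odziej \cite{Ko} showed that much rougher measures still come from continuous metrics. This paper asks how rough the measure may be over a non-archimedean field.

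Let $k$ be an algebraically closed field, complete for a non-trivial non-archimedean absolute value, such as $\mathbb{C}_p$. Let $X$ be a smooth connected projective variety of dimension $d\geq1$ over $k$, with an ample line bundle $L$. For a positive Radon measure $\mu$ of mass $\deg_L(X)$ on the Berkovich space $X^{\an}$, Liu \cite{Li} posed two questions.
\begin{description}
\item[(E)] Is $\mu$ the Chambert-Loir measure $c_1(\overline{L})^{\wedge d}$ of a continuous semi-positive metric on $L$?
\item[(U)] Does $\mu$ determine this metric up to scaling?
\end{description}

Yuan and Zhang \cite{YZ} settled (U). Liu answered (E) when $X$ is a totally degenerate abelian variety and $\mu$ has a smooth positive density on the skeleton $\dR^d/\Lambda$. This was extended to all measures on the canonical skeleton of any abelian variety in \cite{BGJK}. Over discretely valued fields, measures on a skeleton of a general $X$ were treated in \cite{BFJ,BGJKM} in residue characteristic zero, and in \cite{GJKM,FGK} assuming resolution of singularities. The closest work is that of S.-W.~Zhang \cite[Theorem B, Corollary 3.2.6]{Zh}, which holds over any complete discretely valued field. He shows that $\mu$ has a H\"older continuous solution if and only if it is dominated by mixed measures of H\"older continuous semi-positive metrics, and that solutions for measures on a skeleton are H\"older with every exponent. He conjectures the same domination criterion for continuous metrics.

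We give a criterion in terms of $\mu$ alone. Replacing $L$ by a power, we assume that $X\subset\dP^n$ is projectively normal and $L=\cO(1)$. We use the chordal distance
\[
\dist(x,y)=\frac{\max_{i,j}|x_iy_j-x_jy_i|}{\max_i|x_i|\cdot\max_j|y_j|}.
\]
A point $x\in X^{\an}$ becomes rational over a complete algebraically closed extension $K$ of $k$. It lies in the {\em tube} $H_t$ around a hypersurface $H$ if its distance to some point of $H(K)$ is less than $\re^{-t}$. Put
\[
\tau_\mu(t)=\sup\left\{\mu(H_t)/m\;\middle|\;m\geq1,\ H\in|L^m|\right\}.
\]
We write a metric on $L$ as $\|\;\|\re^{-\f}$, where $\|\;\|$ is the standard metric, and call $\f$ a {\em solution} for $\mu$ if this metric answers (E). Its modulus of continuity is
\[
\Omega_\f(t)=\sup\left\{|\f(x)-\f(y)|\;\middle|\;x,y\in X(k),\ \dist(x,y)\leq\re^{-t}\right\},
\]
and $\f$ is {\em $\beta$-H\"older} if $\Omega_\f(t)=O(\re^{-\beta t})$.

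\begin{theon}[Theorem \ref{main}]
Let $\mu$ be a positive Radon measure of mass $\deg_L(X)$ on $X^{\an}$.
\begin{itemize}
\item[(a)] There is a solution which is constant on all balls of some fixed radius if and only if $\tau_\mu(t)=0$ for large $t$.
\item[(b)] There is a H\"older solution if and only if $\tau_\mu(t)=O(\re^{-\alpha t})$ for some $\alpha>0$. The solution is then $\beta$-H\"older for every $\beta<\alpha/d$. Conversely, a $\beta$-H\"older solution gives this bound with $\alpha=\beta$.
\item[(c)] There is a solution if $\tau_\mu(t)=O(t^{-a})$ for some $a>d$, and only if $\tau_\mu(t)=o(t^{-1})$.
\end{itemize}
\end{theon}

On every $X$ these exponents are the best possible, and $\beta=\alpha/d$ fails when $d\geq2$ (Proposition \ref{sharp}). Part (a) applies to all measures on a skeleton, in particular to Liu's. Part (b) applies to measures which do not charge any skeleton: if $X$ is defined over a local field $K$, then every volume form of the right mass on the compact manifold $X(K)$, even with an $L^q$ density for some $q>1$, has a H\"older solution. For the Haar measure of an abelian variety the solution is Lipschitz and no better (Corollary \ref{padic}).

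One would like to close the gap in (c) by a necessary and sufficient size condition. Our second result says that there is none.

\begin{theon}[Theorem \ref{counter}]
If $d\geq2$, there are measures $\mu,\nu$ of mass $\deg_L(X)$ with $C^{-1}\nu\leq\mu\leq C\nu$ for a constant $C$, such that $\nu$ has a solution and $\mu$ has none.
\end{theon}

On $\dP^d$ the example descends to every complete discretely valued field, so it disproves the non-archimedean case of \cite[Conjecture 3.2.1]{Zh}.

The heart of the paper is Proposition \ref{apriori}. A set whose mass is large compared with $\tau_\mu(t)$ contains many points at which sections can be interpolated at scale $\re^{-t}$. A metric with poles at these points then forces the level sets of an irregular solution to grow too fast.

Several ideas come from elsewhere. Regularization by Taylor coefficients on small balls, and the use of the estimates of \cite{BJ} at the Gauss points of these balls, are already in \cite{Zh}. The Legendre transform of Section \ref{sec_balls} is modelled on Kiselman's \cite{Ki}, as used for the complex H\"older theory in \cite{DDG}; the complex characterization by super-potentials is in \cite{DN}. The bases in Lemma \ref{interp} are approximately balanced in the sense of Donaldson \cite{Do}.

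We write $|z|=\max_i|z_i|$ for a vector $z$, $V=\deg_L(X)$, and $k^\circ$ for the valuation ring of $k$. The letter $C$ denotes constants which may change from line to line.

\section{Metrized line bundles}

This section collects the known facts on metrics and measures that we need, and adds a bound for atoms.

\medskip
{\em Potentials.} For a form $s$ of degree $m$ we have $\|s\|(z)=|s(z)|/|z|^m$. For rational $a\geq0$, consider finite maxima of functions
\[
c+\sum_i\lambda_i\log\|s_i\|,\qquad c\in\dR,\quad\lambda_i\in\mathbb{Q}_{\geq0},\quad\sum_i\lambda_i\deg s_i\leq a.
\]
Let $\cP(a)$ be the uniform closure of those maxima which are finite on $X^{\an}$, and put $\cP=\cP(1)$. These sets are convex and stable under maxima, and $\cP(a)+\cP(b)\subset\cP(a+b)$. The functions $\frac1m\max_i\log\|s_i\|$, with $s_i\in\rH^0(L^m)$ having no common zero, are dense in $\cP$. The continuous semi-positive metrics on $L$ are exactly the $\|\;\|\re^{-\f}$ with $\f\in\cP$ \cite[Theorem 7.8]{BE}.

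\medskip
{\em Measures.} We call a function on an open set {\em psh} if it is locally a uniform limit of functions $\frac1m\max_i\log|f_i|$, where the $f_i$ are analytic without common zero. We write $\theta$ for the curvature of $\|\;\|$, and $\theta_\f=a\theta+\ddc\f$ for $\f\in\cP(a)$.
\begin{description}
\item[(M1)] Psh functions have a positive measure $\ddc u_1\wedge\cdots\wedge\ddc u_d$. It is local, symmetric, multilinear and continuous under locally uniform convergence. It vanishes if some $u_i$ is $\log|f|$ with $f$ invertible. For $\f_i\in\cP(a_i)$ it gives Chambert-Loir's measure $\theta_{\f_1}\wedge\cdots\wedge\theta_{\f_d}$, of mass $a_1\cdots a_dV$. See \cite[\S5.6, \S6.9]{CLD} and \cite[\S8.1]{BE}.
\item[(M2)] Let $S$ be a product of $d-1$ forms $\theta_{\f_i}$. On differences of elements of $\cP(a)$, the pairing $\langle v,w\rangle_S=-\int v\,\ddc w\wedge S$ is symmetric and positive semi-definite \cite[Theorem 2.1]{YZ}.
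\item[(M3)] Let $g$ be convex and piecewise affine on $\dR^d$. The measure of $g(-\log|z_1|,\dots,-\log|z_d|)$ on $\mathbb{G}_m^{d,\an}$ is $d!\sum_p\mathrm{vol}(\partial g(p))\delta_{\zeta_p}$. Here $p$ runs over the vertices of $g$, and $\zeta_p$ is the Gauss point of the polydisc with radii $\re^{-p_1},\dots,\re^{-p_d}$. See \cite[\S4]{Li} and \cite{Vi}.
\end{description}
The symmetry in (M2) gives, for $\f,\psi,u,u'\in\cP(a)$,
\begin{equation}\label{cln}
\Big|\int(\f-\psi)(\theta_u^d-\theta_{u'}^d)\Big|\leq d\,a^dV\osc(u-u').
\end{equation}

\begin{lem}\label{atom}
Let $p,p'\in\dR^d$ with $p'_l<p_l$ for all $l$. On the polydisc with Gauss point $\zeta_{p'}$, let $u$ be a uniform limit of finite functions $\frac1m\max_i\log|f_i|$. Then $(\ddc u)^d$ has mass at most $(u(\zeta_{p'})-u(\zeta_p))^d/\prod_l(p_l-p'_l)$ at $\zeta_p$.
\end{lem}
\begin{proof}
The function $q\mapsto u(\zeta_q)$ is convex, and $u(\zeta_q)$ is the maximum of $u$ on the polydisc of $\zeta_q$. Taking $q$ on the segment $[p,p']$, we get
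\[
u\leq u':=u(\zeta_p)+\big(u(\zeta_{p'})-u(\zeta_p)\big)\max\Big\{0,\max_l\frac{p_l+\log|z_l|}{p_l-p'_l}\Big\},
\]
with equality at $\zeta_p$. For $\eta>0$, the function $\max(u+\eta,u')$ has the same mass at $\zeta_p$ as $u$. It tends uniformly to $u'$ as $\eta\to0$. So this mass is at most that of $u'$, which is given by (M3).
\end{proof}

{\em Energy.} For $\f\in\cP$ and a positive measure $\mu$ of mass $V$, put
\[
E(\f)=\frac1{d+1}\sum_{i=0}^d\int\f\,\theta_\f^i\wedge\theta^{d-i},\qquad F_\mu(\f)=E(\f)-\int\f\,\rd\mu.
\]
The functional $E$ is concave and non-decreasing, and $E(\f+c)=E(\f)+cV$. The {\em energy} of $\mu$ is $\sup_{\cP}F_\mu$. We use three results of Boucksom and Jonsson \cite[\S1, \S2]{BJ}, valid over every non-archimedean field.
\begin{description}
\item[(E1)] There is $C$ with $V\sup\f\leq\int\f\,\theta^d+C$ for all $\f\in\cP$.
\item[(E2)] A function $\f\in\cP$ maximizes $F_\mu$ if and only if $\theta_\f^d=\mu$.
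\item[(E3)] If $\mu$ has finite energy and $(\f_j)$ is a maximizing sequence for $F_\mu$, then $\int(\f_i-\f_j)\,\rd(\nu-\mu)\to0$ as $i,j\to\infty$, uniformly for $\nu$ of bounded energy.
\end{description}
In (E2), one direction is concavity. The other holds because $\theta_{\f_j}^d\to\mu$ along every maximizing sequence. For (E3), such a sequence is Cauchy for the Dirichlet functional, and one applies the H\"older estimate \cite[Theorem 2.24(iv)]{BJ}. None of this uses continuity of envelopes.

\section{Balls and regularization}\label{sec_balls}

Here we show that the supremum of a potential over small balls is again almost a potential.

\medskip
{\em Uniform charts.} We write $B(x,r)$ for the closed ball and $B^-(x,r)$ for the open one.

\begin{prop}\label{charts}
There are an integer $\kappa\geq0$, a number $t_0\geq1$ and $\rho\in\cP(\kappa)$ with $1-t_0\leq\rho\leq0$, such that the following holds for every complete algebraically closed $K\supset k$ and $x\in X(K)$.

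(a) Some homogeneous coordinate has norm one on $B(x,\re^{-t_0})$. Some $d$ of the associated affine coordinates, centered at $x$, map this ball isomorphically and isometrically onto the polydisc of radius $\re^{-t_0}$. The function $\rho$ is constant on the ball.

(b) For $s\in\rH^0(L^m)$ there are forms $s_i$ over $k$ and integers $k_i\geq0$, independent of $x$, with $\deg s_i\leq m+\kappa k_i$, such that
\begin{equation}\label{taylor}
\sup_{B(x,\re^{-t})}\log\|s\|=\max_i\big(\log\|s_i\|(x)-k_i(t+\rho(x))\big),\qquad t\geq t_0.
\end{equation}
The coefficients of the $s_i$ are bounded, each value of $k_i$ occurs finitely often, and $s_i=s$ when $k_i=0$. If $\mathrm{div}(s)$ is smooth, the $s_i$ with $k_i\leq1$ have no common zero on $X$.
\end{prop}
\begin{proof}
Let $\hat X\subset\mathbb{A}^{n+1}$ be the cone over $X$. Fix finitely many forms over $k^\circ$, of the same degree, which generate the ideal sheaf of $X$. A {\em frame} consists of a vector $f$ of $n-d$ of these forms and a splitting $z=(z',z'')$ into $d+1$ and $n-d$ variables. Put $J=\partial f/\partial z''$ and $\Delta=\det J$. Let $\kappa=2\deg\Delta$ and $\rho=2\log\max\|\Delta\|$, the maximum being over all frames. It is finite since $X$ is smooth. Take $t_0\geq1+2\sup|\rho|$ with $\re^{-t_0}\in|k^\times|$.

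Taylor's formula gives
\[
f(z'+\Delta^2w,z''+\Delta y)=f(z)+\Delta J\big(y+J^{\mathrm{adj}}R(z,w,y)\big),
\]
where $R$ has coefficients in $k^\circ$ and equals $(\partial f/\partial z')w$ up to terms of order at least two in $(w,y)$. The equation $y=-J^{\mathrm{adj}}R$ has a unique solution $y(z,w)$ with entries in $k^\circ[z][[w]]$ and $y(z,0)=0$. For $|z|\leq1$ and $|w|<1$, its sum is the only solution with $|y|<1$, by contraction. Put $\Psi(z,w)=(z'+\Delta^2w,z''+\Delta y(z,w))$. It is homogeneous of weight one if $z$ has weight one and $w$ has weight $1-\kappa$. Hence $s(\Psi(z,w))=\sum_Is_I(z)w^I$, where the $s_I$ are forms of degree $m+(\kappa-1)|I|$ with bounded coefficients.

Lift $x$ to $z\in\hat X(K)$ with $|z|=1$. Put $D=\re^{\rho(x)/2}$ and $r=\re^{-t}$, so that $r<D^4$. For every frame, $\Psi(z,\cdot)$ takes values in $\hat X$: it is constant if $\Delta(z)=0$, and otherwise $\hat X=\{f=0\}$ near $z$. By Cramer's rule the entries of $J^{\mathrm{adj}}\partial f/\partial z'$ are maximal minors of $\partial f/\partial z$, so they are bounded by $D$. Therefore
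\[
|\Psi(z,w)-z|\leq\max(D^2|w|,|w|^2)=D^2|w|\qquad\text{for }|w|\leq r/D^2.
\]
If $|\Delta(z)|=D$, the uniqueness of $y$ shows that every point of $\hat X$ within distance $r$ of $z$ is of this form. So the supremum in \eqref{taylor} is the logarithm of the largest Gauss norm of $s(\Psi(z,\cdot))$ on $|w|\leq r/D^2$ over all frames. This proves (b), with $i$ running over pairs of a frame and a multi-index $I$, and $k_i=|I|$.

For a frame with $|\Delta(z)|=D$, Euler's relation gives $|z''|\leq|z'|$. So one of the coordinates $z'$ has absolute value one. Keeping it fixed, we identify $B(x,r)$ with a polydisc in the other $d$ coordinates $z'$. The inverse map is given by power series bounded by $r$, hence is $1$-Lipschitz. Finally $\rho$ is constant on the ball since $r<D$.
\end{proof}

{\em Gauss points and tubes.} For $x\in X^{\an}$ and $t\geq t_0$, make $x$ rational over some $K$ and let $\sigma_tx\in X^{\an}$ be the image of the Gauss point of $B(x,\re^{-t})$. Then $\log\|s\|(\sigma_tx)$ is given by \eqref{taylor}. So $\sigma_tx$ does not depend on $K$, is continuous in $(t,x)$, and tends to $x$ as $t\to\infty$. Every point of a ball is a center, so $\sigma_t\sigma_{t'}=\sigma_t$ for $t\leq t'$. By monotonicity in $t$, also $\sigma_{t'}\sigma_t=\sigma_t$. Thus $\sigma_t$ is a retraction onto a compact set $X_t$, which increases with $t$.

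A power series has a zero in an open polydisc exactly when its constant term is smaller than its Gauss norm. So for $H=\mathrm{div}(s)$,
\begin{equation}\label{tube}
H_t=\{x\in X^{\an}\;|\;\|s\|(x)<\|s\|(\sigma_tx)\}.
\end{equation}
This set is open and disjoint from $X_t$. For $\f\in\cP$ we put $\f_t=\f\circ\sigma_t$. It is convex and non-increasing in $t$, and $\Omega_\f(t)=\sup(\f_t-\f)$. This tends to zero by Dini's theorem.

For $x\in X(k)$ let $\lambda_{x,t}=\max(\log\dist(\cdot,x),-t)$, an element of $\cP$.

\begin{lem}\label{poles}
(a) For $t_0<t\leq T$ we have $\ddc\lambda_{x,t}\wedge(\ddc\lambda_{x,T})^{d-1}=\delta_{\sigma_tx}$ on $B^-(x,\re^{-t_0})$.

(b) There is $C_1>0$ with $\f_t\geq\sup\f-C_1t$ for all $\f\in\cP$ and $t\geq t_0$.
\end{lem}
\begin{proof}
(a) By locality we may compute on $\dP^d$. By (M3), the measure of $a\lambda_{x,t}+b\lambda_{x,T}$ contains $((a+b)^d-b^d)\delta_{\sigma_tx}+b^d\delta_{\sigma_Tx}$, and this is all of its mass. Compare the coefficients of $ab^{d-1}$.

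(b) By continuity we may take $x\in X(k)$ and $t>t_0$. If $\sup\f=0$, then (a), \eqref{cln} and (E1) give $-\f_t(x)\leq\int(-\f)\theta_{\lambda_{x,t}}^d\leq C+dVt$.
\end{proof}

{\em Legendre transform.} For $c>0$ put $\f_{t,c}=\inf_{t'\geq t}\big(\f_{t'}+c(t'-t)\big)$.

\begin{prop}\label{kiselman}
For $\f\in\cP$, $t\geq t_0$ and rational $c>0$, we have $\f_{t,c}+c\rho\in\cP(1+\kappa c)$.
\end{prop}
\begin{proof}
The transform is continuous for the uniform norm, so let $\f=\frac1m\max_j\log\|s_j\|$. By \eqref{taylor} we have $\f_{t'}=\max_i(g_i-a_i(t'+\rho))$, where $a_i=k_i/m$ and $mg_i$ is the logarithm of the norm of a form of degree at most $m(1+\kappa a_i)$. As $t'+\rho\geq1$, finitely many $i$ suffice for all $t'\geq t$. Linear programming duality gives
\[
\f_{t,c}=\max_p\sum_ip_i\big(g_i-a_i(t+\rho)\big),
\]
where $p$ runs over the vertices of the rational polytope $\{p_i\geq0,\ \sum p_i=1,\ \sum p_ia_i\leq c\}$, and $0\cdot(-\infty)=0$. Put $\bar a=\sum p_ia_i$. After adding $c\rho$, each term is $\sum p_ig_i+(c-\bar a)\rho$ plus a constant. Its degree is at most $1+\kappa\bar a+\kappa(c-\bar a)$.
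\end{proof}

\begin{cor}\label{reg}
(a) There is an integer $c_0$ with $\f_t+c_0\rho\in\cP(1+\kappa c_0)$ for all $\f\in\cP$ and $t\geq t_0+1$.

(b) Let $\f\in\cP$ with $\sup\f=0$, let $t\geq t_0$, and let $b\geq t_0+\kappa\sup|\f_t|$ be an integer. For every rational $h>0$ there is $\psi\in\cP$ with
\[
\min(\f_{t+2b}-h,\ \f+h)\leq\psi\leq\f_t.
\]
In particular $\Omega_\f(t+2b)\leq2\sup\{\sup(\psi-\f)\;|\;\psi\in\cP,\ \psi\leq\f_t\}$.
\end{cor}
\begin{proof}
(a) Take $c_0\geq C_1(t_0+1)$. Then $\f_{t_0}-\f_{t_0+1}\leq c_0$, so convexity gives $\f_{t,c_0}=\f_t$.

(b) Put $c=h/b$ and $\psi=(\f_{t,c}+c\rho)/(1+\kappa c)-\kappa c\sup|\f_t|$. Since $\f_{t,c}\leq\f_t\leq0$ and $-t_0\leq\rho\leq0$, we have $\f_{t,c}-h\leq\psi\leq\f_t$. Splitting the infimum at $t'=t+2b$ gives $\f_{t,c}\geq\min(\f_{t+2b},\f+2h)$. For the last claim let $h$ tend to $\Omega_\f(t+2b)/2$.
\end{proof}

\section{Two estimates for the measure}

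We now compare $\Omega_\f$ with $\tau_\mu$, for $\mu=\theta_\f^d$, in both directions.

\medskip
{\em From the metric to the measure.}

\begin{prop}\label{converse}
Let $\f\in\cP$ and $\mu=\theta_\f^d$. If $\f_t=\f$, then $\mu$ is supported on $X_t$. In general,
\[
\tau_\mu(T)\leq C\,\frac{\Omega_\f(t)}{T-t}\qquad\text{for }t_0+1\leq t<T.
\]
\end{prop}
\begin{proof}
Suppose $\f_t=\f$ and put $\nu=(\sigma_t)_*\mu$. For $\psi\in\cP$ we have $F_\nu(\psi)\leq F_\mu(\psi)\leq F_\mu(\f)=F_\nu(\f)$. So $\mu=\nu$ by (E2). The same argument applies to powers of $L$.

In general let $H=\mathrm{div}(s)\in|L^m|$. Let $g\in\cP$ be the maximum of $\frac1m\log\|s\|$ and a constant, chosen so negative that $g=\frac1m\log\|s\|$ on $X_T$. The function $f=g_t-g_T$ is non-negative and vanishes on $X_t$. On $H_T$, the maximum in \eqref{taylor} at $T$ is attained with $k_i\geq1$, so $f\geq(T-t)/m$. Put $u=\f+c_0\rho$ and $u'=\f_t+c_0\rho$. By Corollary \ref{reg}(a), both lie in $\cP(1+\kappa c_0)$, and $f$ is a difference of two elements of this set. The first part gives $\int f\,\theta_{u'}^d=0$. Since $\mu\leq\theta_u^d$, \eqref{cln} yields $\int f\,\rd\mu\leq C\,\Omega_\f(t)$.
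\end{proof}

{\em Interpolation in sets of large mass.}

\begin{lem}\label{interp}
Let $t\geq t_0$ and $m\geq1$. Let $U\subset X^{\an}$ be open with $\mu(U)>0$ and $\mu(U)\geq4m\tau_\mu(t)$. There are $N\geq m^d/(4\cdot d!)$ points $x_j\in U\cap X(k)$ and sections $\ell_j\in\rH^0(L^m)$ such that $\ell_j(x_j)\neq0$, $\ell_i(x_j)=0$ for $i\neq j$, and
\[
\|\ell_i\|(\sigma_tx_j)\leq\re^2\|\ell_j\|(x_j)\qquad\text{for all }i,j.
\]
\end{lem}
\begin{proof}
Let $R=\dim\rH^0(L^m)\geq m^d/d!$. To a basis $\mathbf{s}=(s_1,\dots,s_R)$ we attach $g=\max_i\log\|s_i\|$ and $g_t=g\circ\sigma_t$.

{\em Step 1.} We claim that
\begin{equation}\label{generic}
\mu\{g_t>g\}\leq m\tau_\mu(t).
\end{equation}
Choose coefficients $c_i$ at random from a set of $q$ elements of $k^\circ$ with distinct residues, and put $s=\sum c_is_i$. For each $x$ we have $\log\|s\|(\sigma_tx)=g_t(x)$ with probability at least $1-1/q$. If moreover $g_t(x)>g(x)$, then $x$ lies in the tube of $\mathrm{div}(s)$ by \eqref{tube}. Average over $s$ and let $q\to\infty$.

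{\em Step 2.} With determinants taken in a fixed basis, put
\[
\Phi(\mathbf{s})=\frac1{\mu(U)}\int_Ug_t\,\rd\mu-\frac1R\log|\det\mathbf{s}|.
\]
This is bounded below, because $g_t\geq\sup g-mC_1t$ and $\log|\det\mathbf{s}|\leq R\sup g+C$. Fix $\eta\in\log|k^\times|$ with $0<\eta\leq1/R$, and a basis with $\Phi(\mathbf{s})<\inf\Phi+\eta/4$. We norm $\rH^0(L^m)$ by declaring $\mathbf{s}$ orthonormal. For $x\in X(k)$ let $e_x$ be the evaluation at $x$, scaled to have norm one, so that $|e_x(s)|=\|s\|(x)\re^{-g(x)}$. Put $U'=U\cap\{g_t<g+1\}$. Let $N\geq0$ be maximal such that some $x_1,\dots,x_N\in U'\cap X(k)$ satisfy
\[
|e_{x_1}\wedge\cdots\wedge e_{x_N}|\geq\re^{-N\eta}.
\]
Cramer's rule gives sections $\ell_i$ of norm at most $\re$ with $e_{x_j}(\ell_i)=\delta_{ij}$. They have the required properties since $x_j\in U'$.

{\em Step 3.} It remains to show $N\geq R/4$. A change of basis in $\mathrm{GL}_R(k^\circ)$ affects neither $g$ nor $\Phi$. So we may assume that $s_{N+1},\dots,s_R$ span the common kernel of the $e_{x_j}$. By maximality of $N$, we have $\log\|s_i\|\leq g-\eta$ for $i>N$ on $U'\cap X(k)$, hence on $U'$ by density. Multiply these $R-N$ sections by a scalar of absolute value $\re^\eta$. The new basis $\mathbf{s}'$ has $g'\leq g+\eta$ everywhere and $g'=g$ on $U'$. By \eqref{generic} for both bases, $g'_t=g'=g=g_t$ on $U$ outside a set of mass at most $\mu(U)/2$. Therefore
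\[
-\frac\eta4<\Phi(\mathbf{s}')-\Phi(\mathbf{s})\leq\frac\eta2-\frac{R-N}R\eta,
\]
and $N>R/4$.
\end{proof}

{\em From the measure to the metric.}

\begin{prop}\label{apriori}
For every integer $l\geq2$ there is a constant $C_l$ with the following property. Let $\f\in\cP$ with $\sup\f=0$, and $\mu=\theta_\f^d$. Let $t\geq t_0$ and $t+4\leq t_1<T$, and let $b\geq t_0+\kappa\sup|\f_{t_1}|$ be an integer. Then
\[
\Omega_\f(t_1+2b)\leq\max\Big\{10\,l\,\Omega_\f(T),\ C_l\frac{T^2}{t_1-t}\,\tau_\mu(t)^{\frac{l-1}{ld}}\Big\}.
\]
\end{prop}
\begin{proof}
Let $\psi\in\cP$ with $\psi\leq\f_{t_1}$, and write $\sup(\psi-\f)=(4l+1)h$. By Corollary \ref{reg}(b), it suffices to bound $h$ by the second term when $h>\Omega_\f(T)$. Replacing $\psi$ by $\max(\psi,-C_1t_1)$, we may assume $-C_1T\leq\psi\leq0$. Since $\f\geq-C_1T-h$, the number $\eps=h/(C_1T)$ is at most one. Put
\[
\delta=t_1-t-3,\qquad M=\lceil T/\delta\rceil\leq8T/(t_1-t),\qquad U_a=\{\psi-\f>a\}.
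\]
Fix $\tau>\tau_\mu(t)$, and $a\geq0$ with $U_{a+4h}\neq\emptyset$. We bound $\mu(U_a)$ from below.

{\em Step 1. A potential with many poles.} Let $m=\max\{1,\lfloor\mu(U_{a+4h})/4\tau\rfloor\}$. Choose $N$ points $x_j\in U_{a+4h}$ and sections $\ell_j$ as in Lemma \ref{interp}. If $\mu(U_{a+4h})<4\tau$, one point and a coordinate of norm one will do. Let $B_j=B^-(x_j,\re^{1-t_1})$. By the Schwarz lemma on $B(x_j,\re^{-t})$, the norm $\|\ell_j\|$ is constant on $B_j$, and $\|\ell_i\|\leq\re^{-\delta}\|\ell_j\|$ there for $i\neq j$. In particular the $B_j$ are disjoint. Put $\gamma=1/(Mm+1)$ and
\[
u^0=\gamma\max_i\big(M\log\|\ell_i\|+\lambda_{x_i,T}\big),\qquad u=\max(u^0-\sup u^0,\,-C_1T)\in\cP.
\]
On $B_j$ the $j$-th term dominates, since $M\delta\geq T$. Its minimum on $B_j$ is its value at $\sigma_Tx_j$, so by Lemma \ref{poles}(b) the truncation has no effect there. Thus $u-\gamma\lambda_{x_j,T}$ is constant on $B_j$. Put $S=\theta_u^{d-1}$.

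{\em Step 2. A test function.} Put $\tilde\psi=(1-\eps)\psi+\eps u-a-h$ and $v=\max(\tilde\psi,\f)-\f$. As $\eps|u-\psi|\leq h$, we have $0\leq v\leq\max(\psi-\f-a,0)$. So $v\leq(4l+1)h$, and $v$ vanishes outside $U_a$ and on $X_{t_1}$. On the other hand $\psi(\sigma_Tx_j)\geq\psi(x_j)$ and $\f(\sigma_Tx_j)\leq\f(x_j)+h$, so $v(\sigma_Tx_j)\geq h$.

On the open set $\{v>0\}$ we have $v=\tilde\psi-\f$. By locality and (M2),
\begin{equation}\label{upper}
(4l+1)h\,\mu(U_a)\geq\int v\,(\theta_\f^d-\theta_{\tilde\psi}^d)=\sum_{i=0}^{d-1}\langle v,v\rangle_{\theta_\f^i\wedge\theta_{\tilde\psi}^{d-1-i}}\geq\eps^{d-1}\langle v,v\rangle_S.
\end{equation}

{\em Step 3. Its energy.} Let $f=\sum_j(\lambda_{x_j,t_1}-\lambda_{x_j,T})$. The $j$-th term has compact support in $B_j$, where the metric $\|\;\|$ is trivial. Lemma \ref{poles}(a) gives
\[
-\ddc f\wedge S=\gamma^{d-1}\sum_j(\delta_{\sigma_Tx_j}-\delta_{\sigma_{t_1}x_j}).
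\]
Hence $\langle v,f\rangle_S\geq\gamma^{d-1}Nh$ and $\langle f,f\rangle_S=\gamma^{d-1}N(T-t_1)$. By the Cauchy-Schwarz inequality, $\langle v,v\rangle_S\geq\gamma^{d-1}Nh^2/T$. We insert this in \eqref{upper} and use $N\geq m^d/(4\cdot d!)$. With $Q=c\,(h/MT)^d$, for a constant $c>0$ depending only on $X$ and $l$, we obtain
\[
\mu(U_a)\geq Qm\geq Q\max\Big\{1,\frac{\mu(U_{a+4h})}{8\tau}\Big\}.
\]

{\em Step 4. Iteration.} The set $U_{4lh}$ is not empty. Taking $a=4(l-1)h,\dots,4h,0$ in turn, we get $V\geq Q^l/(8\tau)^{l-1}$. So $h\leq CMT\tau^{(l-1)/ld}$, and we let $\tau$ decrease to $\tau_\mu(t)$.
\end{proof}

\section{A Calabi-Yau theorem}

We first solve the equation for measures on $X_t$. The general case follows by approximation, and we end with the applications.

\medskip
{\em Measures on $X_t$.} The next lemma is the device used in \cite{Zh}.

\begin{lem}\label{cauchy}
Let $\mu$ have finite energy, and let $(\f^j)$ be a maximizing sequence for $F_\mu$ such that $\int\f^j\,\rd\mu$ converges. Then $\f^j$ converges uniformly on every $X_T$.
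\end{lem}
\begin{proof}
For $y\in X_T$, the measure $V\delta_y$ has energy at most $VC_1T$ by Lemma \ref{poles}(b). Apply (E3).
\end{proof}

\begin{prop}\label{finite}
Every positive measure $\mu$ of mass $V$ supported on $X_t$ has a solution $\f$, and $\Omega_\f(T)=0$ for large $T$.
\end{prop}
\begin{proof}
By Lemma \ref{poles}(b), $\mu$ has finite energy, and there is a maximizing sequence with $\sup\f^j=0$ and $\int\f^j\,\rd\mu$ convergent. By Lemma \ref{cauchy}, for each $T$ the functions $\f^j_T$ converge uniformly on $X^{\an}$.

We claim that the limit does not depend on $T\geq t+2b$, where $b=\lceil t_0+\kappa C_1t\rceil$. Fix a rational $h>0$ and let $\psi^j$ be given by Corollary \ref{reg}(b) for $\f^j$. Then $\max(\f^j,\psi^j)=\f^j$ on $X_t$, so $\max(\f^j,\psi^j)$ is another maximizing sequence with the same integrals. Lemma \ref{cauchy}, applied to the two sequences interlaced, gives $\psi^j<\f^j+h$ on $X_T$ for large $j$. Hence $\f^j_{t+2b}<\f^j+2h$ on $X_T$, that is, $0\leq\f^j_{t+2b}-\f^j_T<2h$ everywhere. This proves the claim.

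Call the limit $\f$, and let $T=t+2b+1$. Since $\f^j_{T-1}-\f^j_T\to0$ uniformly, convexity gives $\f^j_{T,c}=\f^j_T$ for each rational $c>0$ and large $j$. By Proposition \ref{kiselman}, $\f+c\rho\in\cP(1+\kappa c)$. Letting $c\to0$, we get $\f\in\cP$, and clearly $\f_T=\f$. Finally $\f^j\leq\f^j_T\leq\f+o(1)$, and $\f^j\to\f$ uniformly on $X_t$. So $F_\mu(\f)\geq\lim F_\mu(\f^j)$, and (E2) applies.
\end{proof}

{\em The general case.}

\begin{theo}[\textbf{Non-archimedean Calabi-Yau}]\label{main}
Let $\mu$ be a positive Radon measure of mass $V$ on $X^{\an}$, and let $0<\eps<1$. Suppose that
\[
G(t)=\sup_{t'\geq t}\ (t')^{1+\eps}\,\tau_\mu(t')^{(1-\eps)/d}
\]
is finite. Then $\mu$ has a solution $\f$, unique up to an additive constant, and
\begin{equation}\label{modulus}
\Omega_\f((1+\eps)t)\leq Ct^{-\eps}G(t)\qquad\text{for all large }t.
\end{equation}
In particular, statements (a), (b) and (c) of the introduction hold.
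\end{theo}
\begin{proof}
Uniqueness is proved in \cite{YZ}. The last sentence follows from \eqref{modulus} with $\eps$ small, and from Proposition \ref{converse} with $T=t+1$ or $T=2t$.

{\em Step 1.} For integers $j\geq t_0$ put $\mu_j=(\sigma_j)_*\mu$. By \eqref{tube} we have $\sigma_j^{-1}(H_t)\subset H_t$, so $\tau_{\mu_j}\leq\tau_\mu$. Let $\f^j$ be the solution for $\mu_j$ given by Proposition \ref{finite}, with $\sup\f^j=0$, and write $\Omega=\Omega_{\f^j}$. Fix $l\geq1/\eps$. All constants below are independent of $j$.

Let $1<\lambda<\Lambda$. Suppose that for all $t\geq t_*$, Proposition \ref{apriori} applies with $t_1=\lambda t$ and some $b$ satisfying $t_1+2b\leq\Lambda t$. Taking $T=(20l)^{1/\eps}\Lambda t$ and using $\tau_\mu\leq V$, we get
\[
(\Lambda t)^\eps\Omega(\Lambda t)\leq\max\big\{\tfrac12T^\eps\Omega(T),\ CG(t)\big\}.
\]
Take the supremum over $[t,\infty)$. It is finite because $\Omega$ vanishes eventually, so the first term can be absorbed. Thus
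\begin{equation}\label{pass}
\Omega(\Lambda t)\leq Ct^{-\eps}G(t)\qquad\text{for }t\geq t_*.
\end{equation}

{\em Step 2.} By Lemma \ref{poles}(b) we can always take $b=O(t)$. So \eqref{pass} holds with $\lambda=2$ and some large $\Lambda$. It gives $\sup|\f^j|\leq C_1\Lambda t_*+\Omega(\Lambda t_*)\leq C$. Now $b$ can be taken constant, and \eqref{pass} holds with $\lambda=1+\eps/2$, $\Lambda=1+\eps$ and a larger $t_*$. This is \eqref{modulus} for all $\f^j$.

{\em Step 3.} For every $\psi\in\cP$ we have
\[
F_\mu(\f^j)\geq F_{\mu_j}(\f^j)\geq F_{\mu_j}(\psi)\geq F_\mu(\psi)-V\Omega_\psi(j).
\]
The left side is bounded. So $\mu$ has finite energy and $(\f^j)$ is a maximizing sequence. By Lemma \ref{cauchy}, a subsequence converges uniformly on every $X_T$. Since $0\leq\f^j\circ\sigma_T-\f^j\leq CT^{-\eps}$, it converges uniformly on $X^{\an}$. The limit lies in $\cP$, satisfies \eqref{modulus} and maximizes $F_\mu$. It is a solution by (E2).
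\end{proof}

{\em Skeleta.} Call a compact set $\Sigma\subset X^{\an}$ {\em monomial} if it lies in an analytic domain with invertible functions $T_1,\dots,T_d$ such that $|\sum c_IT^I|=\max|c_IT^I|$ on $\Sigma$ for all polynomials over $k$. Liu's torus $\dR^d/\Lambda$ and the skeleton of a strictly semistable model are finite unions of monomial sets.

\begin{cor}
A positive measure of mass $V$ supported on a finite union of monomial sets has a solution which is constant on all balls of some fixed radius.
\end{cor}
\begin{proof}
We show that a monomial set $\Sigma$ lies in some $X_t$. The defining identity survives if $T_l$ is multiplied by a function $u$ with $|u-1|<1$. After cutting $\Sigma$ into finitely many pieces, we may therefore assume that each $T_l$ is a quotient of two forms without zeros on $\Sigma$. For large $t$ we then have $|T_l/T_l(x)-1|<1$ on $B(x,\re^{-t})$, for all $x\in\Sigma$. So the rational map $(T_1,\dots,T_d)$ sends all $\sigma_{t'}x$ with $t'\geq t$ to the same point $\zeta_p$ as $x$. This map is generically finite, so its fibre over $\zeta_p$ is finite. The path $t'\mapsto\sigma_{t'}x$ is thus constant, and $\sigma_tx=x$.
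\end{proof}

{\em Volume forms over local fields.} Let $K\subset k$ be a local field with uniformizer $\varpi$, normalized so that $|\varpi|^{-1}$ is the order of its residue field. Suppose that $X\subset\dP^n$ is defined over $K$. The charts of Proposition \ref{charts}(a) at points of $X(K)$ are defined over $K$. Let $\rd x$ be the measure on $X(K)\subset X^{\an}$ which is the standard Haar measure in these charts.

\begin{cor}\label{padic}
Let $\mu=f\,\rd x$ be positive of mass $V$.

(a) If $f\in L^q$ with $q>1$, then $\mu$ has a solution, which is $\beta$-H\"older for all $\beta<(1-1/q)/d$.

(b) If $X$ is an abelian variety and $f$ is locally constant, then $\Omega_\f(t)\asymp\re^{-t}$ for the solution $\f$.
\end{cor}
\begin{proof}
(a) Let $H=\mathrm{div}(s)\in|L^m|$ and $r=\re^{-t}\in|K^\times|$ be small. For a ball $B$ of radius $r$ centered in $X(K)$, scale $B$ and $s|_B$ to have radius and norm one, and let $w(B)$ be the degree of the reduction of $s|_B$. We claim that
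\begin{equation}\label{crofton}
\sum_Bw(B)\leq Cmr^{1-d}.
\end{equation}
We work in one of finitely many charts. We have $w(B)\leq\sum_lw_l(B)$, where $w_l$ is the degree in the $l$-th variable. Fix $l$ and one of the $O(r^{1-d})$ balls $B'$ in the other variables. On the line above a point of $B'(k)$ with general reduction, $s$ has exactly $w_l(B)$ zeros in each $B$ above $B'$, counted with multiplicity. These are isolated points of the intersection of $H$ with $d-1$ hyperplanes. B\'ezout's inequality bounds their number by $mV$, which proves \eqref{crofton}.

If $x\in X(K)\cap H_t$, then $w(B(x,r))\geq1$. So $H_t$ has $\rd x$-mass at most $Cmr$. H\"older's inequality gives $\tau_\mu(t)\leq Cr^{1-1/q}$, and Theorem \ref{main} applies.

(b) Passing from $B(x,r)$ to $B(x,|\varpi|r)$ lowers the supremum of $\log\|s\|$ by at most $w(B(x,r))\log|\varpi|^{-1}$. Summing \eqref{crofton} over all smaller radii, we obtain
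\begin{equation}\label{mean}
\int(g_t-g)\,\rd x\leq C\re^{-t}
\end{equation}
for $g=\frac1m\log\|s\|$. If $g=\frac1m\max_i\log\|s_i\|$, a general $k^\circ$-linear combination $s$ has $\frac1m\log\|s\|\leq g$, with equality on the finite set $\sigma_t(X(K))$. So \eqref{mean} holds for all $g\in\cP$.

The Haar measure of $X(K)$ has a positive locally constant density. Hence $\mu$ is invariant under every small compact open subgroup $\Gamma$. Addition is Lipschitz, like every morphism of projective varieties. So we may assume that the embedding of $X$ and its composite with translation by $a\in\Gamma$ are at distance less than one. On a common model they induce the same map of the reduced special fibre, so the two pull-backs of $\cO(1)$ are numerically equivalent there. Semi-positivity and the measure of a model metric depend only on this numerical class. It follows that $\f(\cdot+a)$ is again a solution for $\mu$. It has the same supremum as $\f$, so it equals $\f$.

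Consequently $(\f_{t+C}-\f)(x)\leq(\f_t-\f)(x+a)$ for $x\in X(K)$ and $a\in\Gamma$. Averaging over $\Gamma$ and using \eqref{mean}, we get $\f_t\leq\f+C\re^{-t}$ on $X(K)$. If $\psi\in\cP$ and $\psi\leq\f_t$, then $\max(\f,\psi-C\re^{-t})$ agrees with $\f$ on $X(K)$ and maximizes $F_\mu$. By uniqueness it equals $\f$. Corollary \ref{reg}(b) now gives $\Omega_\f(t)\leq C\re^{-t}$. For the lower bound, a coordinate hyperplane through a point of the support of $\mu$ shows that $\tau_\mu(t)\geq\re^{-t}/C$, and Proposition \ref{converse} applies.
\end{proof}

\begin{rem}
We do not know whether (b) holds for every smooth projective variety.
\end{rem}

\section{The limits of the theorem}

In this last section we show that the exponents above cannot be improved, and that no size condition answers (E).

\medskip
{\em Sharpness of the exponents.}

\begin{prop}\label{sharp}
On every $X$ there are positive measures of mass $V$ of the following kinds.
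\begin{itemize}
\item[(a)] For $0<a\leq d$, one with $\tau_\mu(t)\asymp t^{-a}$ and no solution.
\item[(b)] For $a>1$, one with $\tau_\mu(t)\asymp t^{-a}$ and a solution. For $\alpha>0$, one with $\tau_\mu(t)\asymp\re^{-\alpha t}$ and an $\alpha$-H\"older solution.
\item[(c)] For $d\geq2$ and $\alpha>0$, one with $\tau_\mu(t)=O(\re^{-\alpha t})$ whose solution is not $(\alpha/d)$-H\"older.
\end{itemize}
\end{prop}
\begin{proof}
All sums run over sufficiently large $j$.

(a) Take $x\in X(k)$ and $\mu=c\sum2^{-ja}\delta_{\sigma_{2^j}x}$. Then $\tau_\mu(t)$ is the mass of the atoms with $2^j>t$. For a solution, Lemma \ref{atom} would give $c2^{-ja}\leq(2^{1-j}\Omega_\f(2^{j-1}))^d$. This contradicts $\Omega_\f\to0$.

(b) Let $H=\mathrm{div}(s)$ be a smooth hyperplane section and $u_j=\max(\log\|s\|,-j)$. Put $\f=\frac12\sum p_ju_j$, where $\sum p_j=1$ and $p_j$ is proportional to $j^{-a-1}$ or to $\re^{-\alpha j}$. We scale $s$ to have coefficients in $k^\circ$. Then $\Omega_\f(t)\leq\sum p_j\max(j-t,0)$, which is $O(t^{1-a})$ or $O(\re^{-\alpha t})$. Proposition \ref{converse} gives the upper bound for $\tau_\mu$, where $\mu=\theta_\f^d$. For the lower bound, note that $\mu\geq2^{-d}\sum p_j\theta_{u_j}\wedge\theta^{d-1}$. The $j$-th product has mass $V$ and is supported on $\{\|s\|\leq\re^{-j}\}$. This set lies in $H_{j-C}$ by \eqref{tube} and the last claim of Proposition \ref{charts}(b).

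(c) Choose points $x_j\in X(k)$ with all mutual distances equal to $\re^{-t_*}$, where $t_*>t_0$. For each $j$ put $y=-\log\dist(\cdot,x_j)$ and $y'=-\log\|\ell\|$, where $\ell$ is the linear form giving the first coordinate of the chart at $x_j$. With $T=4^j$ and $b=2^{-j}$, define
\[
u_j=-\min\big\{y'/2,\ y,\ by+(1/2-b)T,\ T/2\big\}\in\cP,\qquad\eps_j^d=b^{1-d}\re^{-\alpha T},\qquad\f=\sum\eps_ju_j.
\]
As $u_j(\sigma_{T-1}x_j)-u_j(x_j)=1/2$, we have $\Omega_\f(T-1)\geq\eps_j/2$. So $\f$ is not $(\alpha/d)$-H\"older.

Tubes are open, so it suffices to bound $\tau$ uniformly for the partial sums. On $\{y<3t_*\}$ we have $u_j=-\min\{y'/2,y,3t_*\}$, a function invariant under $\sigma_{6t_*}$. By locality and Proposition \ref{converse}, the measure outside the balls $B_j=\{y>2t_*\}$ is carried by $X_{6t_*}$. On $B_j$ the other $u_i$ are constant, and (M3) gives two atoms. The first is at $\zeta_{(T,\dots,T)}\in X_T$ and has mass $\eps_j^db^{d-1}/2\leq\re^{-\alpha T}$. The second is at $\zeta_{(2y_*,y_*,\dots,y_*)}$, where $2y_*=\frac{1-2b}{1-b}T\leq(1-b)T$. It lies in $X_{(1-b)T}$ and has mass at most $\eps_j^d\leq\re^{-\alpha(1-b)T}$. Since $H_t$ misses $X_t$, we get $\tau(t)\leq C\re^{-\alpha t}$.
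\end{proof}

{\em Comparable measures.} The idea is to take a curve which enters the open unit polydisc many times. A bounded potential can treat the pieces inside the polydisc independently, but only as far as the degree of the line bundle allows.

\begin{theo}\label{counter}
Let $d\geq2$. There are positive measures $\mu,\nu$ of mass $V$ on $X^{\an}$ with $C^{-1}\nu\leq\mu\leq C\nu$, such that $\nu$ has a solution and $\mu$ has none.
\end{theo}
\begin{proof}
Until Step 4 we take $X=\dP^d$, with affine coordinates $z_1,\dots,z_d$, and $U=\{|z|<1\}$. Fix $\varpi\in k$ with $0<|\varpi|<1$. The data in Step 1 depend on an integer $j\geq1$, which we omit from the notation.

{\em Step 1. The curves.} Put $\delta=2^{-j}\log|\varpi|^{-1}$, $N=4^j$ and $y=-\delta-\log|z_1|$. Choose integers $n_0,\dots,n_{2N+1}$ congruent to $-6$ modulo $2^j$, with $n_0\geq12$ and $n_i\geq3n_{i-1}$. The monomials $M_i=\varpi^{-(n_i+6)/2^j}z_1^{n_i}$ satisfy $\log|M_i|=6\delta-n_iy$. With products over $1\leq i\leq2N+1$, put
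\[
P=z_1M_0\prod_{i\text{ even}}(1+M_{i-1}M_i),\qquad Q=\prod_{i\text{ odd}}(1+M_{i-1}M_i),\qquad R=P/Q.
\]
The zeros of the $i$-th factor lie at $y=b_i:=12\delta/(n_{i-1}+n_i)<\delta$. In particular $P$ and $Q$ have no common zero.

From now on $i$ is odd. For $i<2N$ let $\cA_i$ be the annulus $b_{i+2}<y<b_i$. These annuli lie in $-2\delta<\log|z_1|<-\delta$, so they are disjoint, also for different $j$. On $\cA_i$ we have
\[
|Q|=|M_0\cdots M_i|,\qquad|R|=|z_1|\,|M_i^{-1}+M_{i+1}|,\qquad\log^+|R|=\log^+|z_1/M_i|+\log^+|z_1M_{i+1}|.
\]
At both ends of $\cA_i$, the limit of $\log|R/z_1|$ is at least $3\delta$. So $|R|>1$ near the ends.

Let $\pi$ be the birational map to $\dP^d$ with homogeneous components
\[
\hat\pi(z_1,\xi_2,\dots,\xi_d)=(Q,\ Qz_1,\ P+\xi_2,\ \xi_3,\dots,\xi_d).
\]
It is an open embedding where $Q\neq0$, and there $\xi_2=Q\cdot(z_2-R)$ and $\xi_l=Qz_l$ for $l>2$. For odd $i\leq2N+1$ put $y_i=6\delta/n_i$. At $y=y_i$ we have $|M_i|=1$ and $|R|=|z_1|$, and $q_i=\log|Q|$ lies in $[0,6(i+1)\delta]$. Let $T$ be a large integer and $t_i=Ty_i$. Let $x_i\in U$ be the image under $\pi$ of $\zeta_{p_i}$, where $p_i=(\delta+y_i,t_i,\dots,t_i)$. Finally put
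\[
\eps_i=\frac{\delta+y_i}{t_i+q_i}\in\mathbb{Q},\qquad m_i=\frac{\delta^d}{y_it_i^{d-1}}.
\]
For large $T$ we have $\eps_i\geq\delta/t_i$.

{\em Step 2. A potential with mass at least $m_i$ at each $x_i$, $i<2N$.} Define
\[
\beta=\eps_i\big(\log\max\{|z_2-R|,|z_3|,\dots,|z_d|\}-\log^+|R|\big)\qquad\text{on }U\cap\{z_1\in\cA_i\},
\]
for all $j$ and $i$, and $\beta=0$ elsewhere. Then $\beta\leq0$, and $\beta$ vanishes near the ends of each annulus. Let $\chi_i\in\cP(n_i+n_{i+1})$ be the function $\log^+|M_i/z_1|+\log^+|z_1M_{i+1}|$, with $|z_1|$ replaced by $\|z_1\|$. On $U\cap\{z_1\in\cA_i\}$ it differs from $\log^+|R|$ by the logarithm of the absolute value of a unit. For each $j$ take $T$ so large that $\sum_i\eps_i(n_i+n_{i+1}+\sup\chi_i)\leq2^{-j}$. We claim that
\[
\phi=\max\{\log\dist(\cdot,0),\ \beta\}+\sum_{j,i}\eps_i\chi_i\quad\text{lies in }\cP(2).
\]
Keep only the terms with $j\leq J$, and replace $\beta$ by $\beta-\eta$ with $0<\eta\in\log|k^\times|$. Near every point, the resulting metric on $\cO(2)$ has a weight of the form $\frac1m\max_l\log|f_l|$. This is clear where $\dist(\cdot,0)>\re^{-\eta}$, and in $U$ off the support of $\beta$. On $U\cap\{z_1\in\cA_i\}$, the term $\eps_i\chi_i$ cancels $\eps_i\log^+|R|$. Semi-positivity of piecewise linear metrics is local and stable under maxima of weights \cite[\S3]{GM}, so this metric is semi-positive. Above the annuli of index $j$ we have $\log\dist(\cdot,0)>-2\delta$. Hence these functions converge uniformly to $\phi$ as $J\to\infty$ and $\eta\to0$, which proves the claim.

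Near $x_i$, the function $\phi$ is the sum of a psh function and
\[
\max\big\{\log|z_1|,\ \log|z_1/M_i|,\ \eps_i\log|\xi_2/Q|,\dots,\eps_i\log|\xi_d/Q|\big\}.
\]
These $d+1$ functions are affine in $\log|z_1|,\log|\xi_2|,\dots,\log|\xi_d|$ and agree at $x_i$. By (M3), $\theta_\phi^d$ has mass at least $n_i\eps_i^{d-1}\geq m_i$ at $x_i$.

{\em Step 3. No $w\in\cP$ has mass at least $50^dm_i$ at each $x_i$, $i<2N$, for infinitely many $j$.} Suppose $w$ has these masses for a given $j$. We may assume $T$ so large that $\hat\pi$ has no zero on the polydisc of $\zeta_{p_{2N+1}}$. Lemma \ref{atom} then applies to $u=w\circ\pi+\log|\hat\pi|$. Since $y_{i+2}\leq y_i/2$ and $t_{i+2}\leq t_i/2$, it gives
\[
u(\zeta_{p_{i+2}})-u(\zeta_{p_i})\geq25\delta.
\]
We have $u(\zeta_{p_i})=w(x_i)+q_i$. Summing over the $N$ odd indices $i<2N$, we get
\[
25N\delta\leq\osc w+q_{2N+1}\leq\osc w+24N\delta.
\]
So $\osc w\geq N\delta=2^j\log|\varpi|^{-1}$, which is possible for only finitely many $j$.

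{\em Step 4. The general case.} Choose a finite separable linear projection $f:X\to\dP^d$. Center and scale the coordinates so that $f^{-1}(U)$ is a disjoint union of $V$ copies of $U$, and lift the $x_i$ to points $\tilde x_i$ in one copy. Let $\nu$ be the measure of the pull-back to $L$ of the metric defined by $\phi/2$. It has mass at least $2^{-d}m_i$ at $\tilde x_i$. Put
\[
\mu=(50V)^d\sum_{j\geq j_0}\sum_{i<2N}m_i\delta_{\tilde x_i}+c\,\nu,
\]
where $j_0$ is so large that the first term has mass at most $V/2$, and $c\in[1/2,1]$ makes the total mass $V$. Then $\mu$ and $\nu$ are comparable.

Suppose that $\mu$ comes from a semi-positive metric on $L$. Its norm under $f$ is a semi-positive metric on $\cO(V)$. Indeed, by Gauss's lemma, the norm of the metric defined by sections $s_l$ is defined by the coefficients of the polynomial $\mathrm{Nm}_f(\sum_lT_ls_l)$, and we pass to uniform limits. Over $U$, the weight of the norm is the sum of the weights on the $V$ sheets. So its $V$-th root has mass at least $50^dm_i$ at $x_i$ for all $j\geq j_0$. This contradicts Step 3.
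\end{proof}

\begin{rem}
Let $K$ be a complete discretely valued field, $k$ its completed algebraic closure, and $\varpi\in K$. On $\dP^d$ the function $\phi$ is defined over $K$, and the points $x_i$ are fixed by the Galois group. A solution over $K$ for the image of $\mu$ would therefore contradict Step 3 after base change. So \cite[Conjecture 3.2.1]{Zh} fails for $\dP^d_K$ when $d\geq2$.
\end{rem}

\end{document}
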